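\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\der}{{\mathrm d}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vf}{\varphi}
\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\tg}{\widetilde g}
\newcommand{\bg}{\bar g}
\newcommand{\hM}{\widehat M}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\lot}{\mathrm{l.o.t.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\begin{document}
\title[Ambient metrics for smooth conformal structures]{Ricci-flat ambient metrics for smooth conformal structures of indefinite signature}
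\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth conformal structure of dimension $n\ge3$ and arbitrary signature locally has a Fefferman--Graham ambient metric that is exactly Ricci-flat, and is locally the conformal infinity of an Einstein metric. No analyticity is assumed. The ambient metric is smooth off the null cone and has a complete asymptotic expansion on each side of it. It exists near every compact set that imprisons no geodesic, in particular over every relatively compact region of a stably causal spacetime. The Einstein equations involved are in general neither elliptic nor hyperbolic.
\end{abstract}
\maketitle

\section{Introduction}

An \emph{ambient metric} for a conformal class $[g]$ of signature $(p,q)$ on an $n$-dimensional manifold $M$ is a Ricci-flat metric of signature $(p+1,q+1)$ of the form
\begin{equation}\label{amb}
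\tg=2\,\der(\rho t)\,\der t+t^2g(\rho),\qquad t>0,\quad|\rho|<\rho_0,
\end{equation}
where $g(\rho)$ is a family of metrics on $M$ with $g(0)=g$. These metrics were introduced by Fefferman and Graham \cite{FG1,FG2}, and they are the main source of conformal invariants and of conformally covariant operators. On either side of the null cone $\{\rho=0\}$ an ambient metric is the cone over an Einstein metric with conformal infinity $[g]$, the \emph{Poincar\'e metric}.

Fefferman and Graham solved the equation $Ric(\tg)=0$ \emph{formally}. The expansion of $g(\rho)$ is determined by $g$ below the order $n/2$. At this order a free term enters, and for even $n$ also a logarithm, whose coefficient is the obstruction tensor. If the data are \emph{real analytic}, the series converges \cite{FG2,Ki}. Examples in which the series can be written down are rare. Leistner and Nurowski \cite{LN} found it for all $pp$-waves, and their existence theorem also assumes analyticity.

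This leaves the question whether a \emph{smooth} conformal structure has a true ambient metric, and not only a formal one. In definite signature it does. On one side of the cone the equation is elliptic, and for closed $M$ it was solved by Gursky and Sz\'ekelyhidi \cite{GS}. On the other side it is hyperbolic, and it was solved by Friedrich \cite{F1} for $n=3$, by Anderson \cite{An} for odd $n$, and by Rodnianski and Shlapentokh-Rothman \cite{RS} in general; see also Hintz \cite{Hi}. In Lorentzian signature one side leads to the anti-de Sitter initial boundary value problem, which was solved for compatible data by Friedrich \cite{F2} and by Enciso and Kamran \cite{EK}. On the other side, however, the Poincar\'e metric has two timelike directions, and in all remaining signatures the equation is \emph{ultrahyperbolic} on both sides. It then has no well-posed Cauchy or Dirichlet problem, and we know of no existence theorem for general smooth data.

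Our main result answers the question in all signatures. Call a compact set $K\subset M$ \emph{non-imprisoning} for $g$ if it contains no inextendible non-constant geodesic of $g$.

\begin{theorem}\label{theo1}
Let $(M,g)$ be a smooth semi-Riemannian manifold of dimension $n\ge3$ and arbitrary signature, and let $K\subset M$ be compact and non-imprisoning. Then over a neighbourhood of $K$ there is a metric $\tg$ of the form \eqref{amb}, with $g(0)=g$, that has the following properties.
\begin{enumerate}
\item For $\rho\ne0$ it is smooth and Ricci-flat.
\item It is of class $C^{k,\alpha}$ whenever $k+\alpha<n/2$, and its second derivatives are locally integrable. Hence $Ric(\tg)=0$ holds across the cone in the sense of distributions, and classically if $n\ge5$.
\item On each side of the cone, $g(\rho)$ is a smooth function of $|\rho|^{1/2}$ if $n$ is odd, and has an asymptotic expansion in $\rho$ and $\rho^{n/2}\log|\rho|$ if $n$ is even. The terms of order less than $n/2$ are those of Fefferman and Graham.
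\end{enumerate}
\end{theorem}

The metric $g$ may be chosen freely in its conformal class. In Section \ref{escape} we use this to obtain

\begin{corollary}\label{cor1}
A smooth conformal manifold of dimension $n\ge3$ has an ambient metric as in Theorem \ref{theo1} near each of its points. If it is Lorentzian and stably causal, for example globally hyperbolic, then it has one over each relatively compact open subset.
\end{corollary}

The loss of smoothness at order $n/2$ belongs to the problem. For even $n$ it is forced by the obstruction tensor. For odd $n$ we show in Section \ref{pp} that the ansatz of \cite{LN} has no smooth solution unless the $pp$-wave is analytic in the transversal variables. We make no uniqueness statement, and the theorem does not apply to a closed manifold as a whole.

The proof is a Nash--Moser iteration on a thin collar. This method was used for equations of real principal type by Goodman and Yang \cite{GY}. Here there are two further difficulties. The equation is singular at infinity. Moreover, a gauge condition cannot be propagated in the usual way, because the ultrahyperbolic equation that it satisfies has no uniqueness theorem. We therefore solve the gauge condition together with the linearised equation. We use Metsaev's modified de Donder gauge \cite{Me}, in which the singular terms become radial Laplacians in the dimensions $n-2$, $n$ and $n+2$ (Section \ref{lin}). The resulting operator is inverted in Section \ref{ultra} with pseudodifferential weights of the kind used by Doi \cite{Do} and in \cite{KPRV}. The gauge condition is restored in Section \ref{solve} by means of a right inverse of the divergence, which is constructed in Section \ref{diver}. The iteration is carried out in Section \ref{conv}.

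\section{The ambient metric and the Poincar\'e metric}

For $\rho=-x^2/2$ and $g_x=g(\rho)$, the metric \eqref{amb} equals $-\der(tx)^2+(tx)^2g_+$, where
\[
g_+=x^{-2}\bg,\qquad \bg=\der x^2+g_x .
\]
It is Ricci-flat if and only if $Ric(g_+)=-ng_+$. We shall prove

\begin{theorem}\label{theo2}
Under the assumptions of Theorem \ref{theo1} there are metrics $g_x$, $0\le x<\ve$, on a neighbourhood of $K$, smooth for $x>0$ and with $g_0=g$, such that $Ric(g_+)=-ng_+$. If $n$ is odd, $g_x$ is smooth up to $x=0$. If $n$ is even, it has an asymptotic expansion in $x^2$ and $x^n\log x$, which may be differentiated. The terms of order less than $n$ are even in $x$ and are determined by $g$.
\end{theorem}

This implies Theorem \ref{theo1}. For $\rho<0$ we put $g(\rho)=g_x$. The metric $-g$ has the same geodesics as $g$, so Theorem \ref{theo2} also gives a family $g^-_x$ with $g^-_0=-g$, and for $\rho=x^2/2$ we put $g(\rho)=-g^-_x$. The substitution $\rho\mapsto-\rho$, $\tg\mapsto-\tg$ shows that this side is Ricci-flat too. The Ricci-flat equation determines the terms of order less than $n/2$ in $\rho$ \cite{FG2}, so they agree on the two sides. This gives the regularity in (2).

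For an arbitrary metric $\bg$ on the collar, let $\G$ be the tensor $Ric(g_+)-\frac12(scal(g_+)+n(n-1))g_+$ of $g_+=x^{-2}\bg$, with its indices raised by $\bg$. It vanishes if and only if $Ric(g_+)=-ng_+$. The formulae for a conformal change give
\begin{equation}\label{G}
\G=Ein(\bg)+\frac{n-1}x\big(\bar\nabla^2x-(\bar\Delta x)\bg\big)+\frac{n(n-1)}{2x^2}\big(\bg^{xx}-1\big)\bg ,
\end{equation}
where $Ein$ is the Einstein tensor. The Bianchi identity reads
\begin{equation}\label{bianchi}
\bar\nabla_a\G^{ab}-(n-1)x^{-1}\G^{xb}+x^{-1}(\bg_{cd}\G^{cd})\,\bg^{xb}=0 .
\end{equation}
Indices $i,j$ refer to $M$, and we write $\vt=x\partial_x$. For $\bg=\der x^2+g_x$ the tangential part of \eqref{G} is
\begin{equation}\label{ode}
(1-g_x\tr_{g_x})\,\vt(\vt-n)g_x=2x^2\big(Ein(g_x)-(\G_{ij})\big)+\vt g_x*\vt g_x ,
\end{equation}
where $*$ denotes an algebraic product formed with $g_x$. The map $1-g_x\tr_{g_x}$ is invertible.

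We use the following formal result \cite[Theorems 3.10 and 4.8]{FG2}, which holds in every signature. There is a one-form determined by $g$, equal to zero for odd $n$, with this property: if it is the divergence of a trace-free symmetric tensor, then there is a family $g^\infty_x$ with $g_0^\infty=g$ and with an expansion as in Theorem \ref{theo2}, for which $\G$ vanishes to infinite order at $x=0$.

\section{Non-imprisoning sets and their escape functions}\label{escape}

Fix an auxiliary Riemannian metric, and let $\cH$ be the Hamiltonian vector field of $g^{ij}\xi_i\xi_j$. Then $|\xi|^{-1}\cH$ descends to the cosphere bundle, and its orbits project to the geodesics. Let $\Sigma$ be the part of this bundle over $K$.

\begin{proof}[Proof of Corollary \ref{cor1}]
Suppose that the Hessian of a function $f$ is negative definite on $\ker\der f$ over $K$. Then $K$ is non-imprisoning. Indeed, the union of the orbits contained in $\Sigma$ is compact. If it were not empty, $f$ would attain a minimum on it, and along the corresponding geodesic we would have $f'=0$ and $f''<0$.

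On a small coordinate ball, $f=-|y|^2$ has this property. A stably causal spacetime has a function $f$ with timelike gradient. Its Hessian with respect to $\mathrm e^{2Cf}g$ is $\nabla^2f-2C\,\der f^2+Cg(\nabla f,\nabla f)g$. For large $C$ this is negative definite on $\ker\der f$ over a given compact set.
\end{proof}

The next construction goes back to \cite{DH}.

\begin{lemma}\label{psi}
If $K$ is non-imprisoning, there is a smooth function $\psi$ on $T^*M\setminus0$, homogeneous of degree zero, with $\cH\psi\ge2|\xi|$ over a neighbourhood of $K$.
\end{lemma}

\begin{proof}
No half orbit lies in $\Sigma$, since its limit set would contain a full orbit. So each $z\in\Sigma$ lies in a flow box whose two ends are disjoint from $\Sigma$. Multiply a transversal bump function by a compactly supported function of the flow parameter that decreases only near the ends and has positive derivative at $z$. The derivative of the product along the flow is non-negative on $\Sigma$ and positive at $z$. A large multiple of a finite sum of such functions is as required.
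\end{proof}

Inside this neighbourhood we fix relatively compact open sets with smooth boundary,
\[
K\subset U\Subset V\Subset V'\Subset V'' .
\]
None of their components is a closed manifold, because $\cH\psi>0$. Let $\hM$ be the double of $\overline{V''}$. We extend from $V'$ to $\hM$ the function $\psi$, the auxiliary metric, the Levi-Civita connection $\nabla$ of $g$, and $g$ as a possibly degenerate symmetric tensor. We write $\tr$ and $\dv$ for the trace and the divergence that $g$ and $\nabla$ define on contravariant tensors.

Let $E$ be an extension operator from $U$ to $\hM$ that is bounded on all Sobolev spaces $H^s$, $s\ge0$ \cite{Se}, with values supported in a compact subset of $V$. We extend the trace and the trace-free part of a symmetric tensor separately, so that $E$ commutes with $\tr$.

\section{A right inverse of the divergence}\label{diver}

Call a linear operator \emph{$U$-local} if it maps sections that vanish on $U$ to sections that vanish on $U$. Such an operator also acts on sections given only on $U$. In this section $\dv$ acts either on vector fields or on \emph{trace-free} symmetric $2$-tensors.

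\begin{lemma}\label{S}
In both cases there are a neighbourhood $U_1\subset V$ of $\overline U$ and a real $U$-local operator $S$ such that $\dv Sw=w$ on $U_1$. The kernel of $S$ has compact support in $V\times V$. Moreover, $S$ is a classical pseudodifferential operator of order $-1$, up to an operator that is bounded from $H^s$ to $H^{s+5}$ for all $s\ge0$.
\end{lemma}

\begin{proof}
The adjoint $\dv^*$ is the gradient or the conformal Killing operator, up to bundle isomorphisms. Its symbol is injective, so $\dv\dv^*$ is strongly elliptic. The Dirichlet problem for $\dv\dv^*$ on $U$ has no kernel. Indeed, an element of the kernel, extended by zero, is a locally constant function or a conformal Killing field near $\overline U$, and these are determined by a finite jet at a point. Hence $S_U=\dv^*(\dv\dv^*)^{-1}$ is a right inverse of $\dv$ that maps $H^s(U)$ to $H^{s+1}(U)$.

Next we build a $U$-local parametrix from conic kernels, following Smith \cite{Sm}; see \cite{IMOT} for a general theory. Work in a chart. For each multi-index with $|\alpha|=3$ there is a differential operator $b_\alpha$ of order two such that $\dv b_\alpha-\partial^\alpha$ has order two. For vector fields this is clear. For trace-free tensors it follows by transposition, in an orthonormal frame, from a classical fact: for $n\ge3$, the third derivatives of a vector field on $\rr^{p,q}$ are linear combinations of the second derivatives of its image under the conformal Killing operator.

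Let $\omega$ be a smooth function on $S^{n-1}$ with integral one. Taylor's formula along rays shows that the kernels
\[
k_\alpha(z)=\frac3{\alpha!}\,z^\alpha|z|^{-n}\omega(z/|z|)
\]
satisfy $\sum_{|\alpha|=3}\partial^\alpha k_\alpha=\delta_0$. Cut them off outside a small ball. Then $w\mapsto\sum b_\alpha(k_\alpha*w)$ is a classical operator of order $-1$ that inverts $\dv$ modulo order $-1$. In a boundary chart with $U=\{y^1>0\}$ it is $U$-local if $\omega$ is supported in $\{z^1<0\}$. A partition of unity now gives $U$-local operators $S^0$ and $R$ of order $-1$, with kernels compactly supported in $V\times V$, such that $\dv S^0w=w-Rw$ near $\overline U$.

Put $S^1=S^0(1+R+R^2+R^3)+ES_UR^4$. Then $\dv S^1w=w-R'w$ near $\overline U$, where $R'=R^4-\dv ES_UR^4$. The operator $R'$ gains four derivatives, and its values vanish on $U$. Let $0\le\zeta_0\le1$ be a cut-off function equal to one near $\overline U$. As $R'$ is compact on $L^2$, the norm of $\zeta_0R'$ on $L^2$ is less than one if $\operatorname{supp}\zeta_0\setminus U$ has small measure. Then $S=S^1(1-\zeta_0R')^{-1}$ has all the stated properties.
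\end{proof}

The first step of the proof also applies to $V''$. Hence the formal solution $g_x^\infty$ exists on $V''$.

\section{The linearised Einstein operator}\label{lin}

Let $\ve>0$ be small. Divide the collar $(0,\ve)\times U$ into the blocks $B_j=(\mathrm e^{-j-1}\ve,\mathrm e^{-j}\ve)\times U$, $j\ge0$. For integers $s\ge0$ put
\[
|T|_{s,\alpha}=\sup_j\|x^{-\alpha}T\|_{H^s(B_j)},\qquad |T|_s=|T|_{s,\beta},\qquad\beta=\frac n2-\frac34 .
\]
Here components refer to $\partial_x$ and $TM$, and the Sobolev norms are formed with $\vt$, $\nabla$ and $\der x/x$. Note that $\frac n2-1<\beta<\min(\frac n2,n-2)$. We look for a solution
\[
g_x=g_x^\infty+x^2Eu
\]
with all $|u|_s$ finite, and write $\G=\G(u)$. Moser's inequalities for products and compositions give, for $u$ and $v$ bounded in $|\cdot|_d$,
\begin{equation}\label{moser}
\begin{gathered}
|\G(u)|_s\le C_{s,l}\big(|u|_{s+2}+\ve^l\big)\ \text{ for all }l,\qquad|\G'(u)v|_0\le C|v|_d,\\
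|\G(u+v)-\G(u)-\G'(u)v|_0\le C|v|_d^2 .
\end{gathered}
\end{equation}

We use the following conventions. Constants do not depend on $\ve$ or $u$. The integer $d$ depends only on $n$ and is increased finitely many times. We put
\[
\mu_s=1+\ve^{-1}|u|_{s+d},
\]
and we assume that a sufficiently high norm of $u$, of an order depending only on $n$, is at most $\ve$. In particular, $\mu_s\le2$ for the finitely many fixed values of $s$ that occur below. The letter $c$ denotes any \emph{coefficient}, that is, a tensor with $\sup|\vt^j\nabla^lc|\le C_s\mu_s$ for $j+l\le s$. By $c\cdot(T,T',\dots)$ we mean a sum of contractions of coefficients with the listed tensors. For example,
\begin{equation}\label{coef}
g_x=g+x^2c,\qquad \G=\ve x^\beta c .
\end{equation}
Let $\gamma_x$ be $g_x^{-1}$ times a cut-off function that is supported in $V''$ and equal to one on $V'$. We put $\Box=\gamma_x^{ij}\nabla_i\nabla_j$ on $\hM$.

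For a symmetric contravariant tensor $T$ and a vector field $w$ on $(0,\ve)\times\hM$ we introduce the components
\begin{gather*}
T_0=x^{2-n}\Big(T^{xx}-\frac{g_{ij}T^{ij}}{n-2}\Big),\qquad T_1=x^{1-n}(T^{xi}),\qquad T_2=x^{-n}(T^{ij}),\\
w_0=x^{1-n}w^x,\qquad w_1=x^{-n}(w^i).
\end{gather*}
We assign the \emph{dimensions} $n-2$, $n$, $n+2$ to $T_0,T_1,T_2$, and $n$, $n+2$ to $w_0,w_1$. On a quantity of dimension $m$ we let $\Delta$ act as the radial Laplacian $\partial_x^2+(m-1)x^{-1}\partial_x$ of $\rr^m$. The operator $D=x^{-1}\partial_x$ raises the dimension by two, and $\ell=\vt+n$ lowers it from $n+2$ to $n$. With these conventions both commute with $\Delta$, and $D\ell=\Delta$.

The model for the operator in \eqref{bianchi} is
\begin{align*}
(\delta T)^x&=\nabla_iT^{xi}+\partial_xT^{xx}-x^{-1}\big((n-2)T^{xx}-g_{ij}T^{ij}\big),\\
(\delta T)^i&=\nabla_jT^{ij}+\partial_xT^{xi}-(n-1)x^{-1}T^{xi}.
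\end{align*}
In components this is
\begin{equation}\label{delta}
(\delta T)_0=DT_0+\dv T_1+\frac{\ell\tr T_2}{n-2},\qquad(\delta T)_1=DT_1+\dv T_2 ,
\end{equation}
so $\delta$ commutes with $\Delta$.

Let $k$ be an arbitrary variation of $\bg=\der x^2+g_x$, and put $\hat k=k-\frac12(\tr_{\bg}k)\bg$. Let $h$ be $-\frac12\hat k$ with its indices raised by $\bg$, and denote the corresponding variation of $\G$ by $Lh$.

\begin{lemma}\label{L}
Over any open subset of $V$ over which $\delta h=0$, we have
\begin{equation}\label{Lh}
Lh=(\Delta+\Box)h+c\cdot(h,\vt h,x\nabla h).
\end{equation}
Moreover, there is a coefficient $c_0$, for which $(c_0T)^i$ does not involve $T^{xx}$, such that over $V$
\begin{equation}\label{linb}
\delta\G=xc_0\G,\qquad\delta Lh=xc_0Lh+b,\qquad b=c\cdot\G\cdot(x^{-1}h,\partial_xh,\nabla h).
\end{equation}
\end{lemma}

\begin{proof}
Put $\nu=n-1$, $\kappa=k(\partial_x,\cdot)$ and $\sigma=\dv_{\bg}\hat k$. By \eqref{coef}, the curvature of $\bg$ and $x^{-1}\bar\nabla^2x$ are coefficients. So, modulo $c\cdot k$, the variation of \eqref{G} is given by
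\[
-2Lh=\bar\Delta\hat k-2\sym\bar\nabla\sigma+(\dv_{\bg}\sigma)\bg+\frac\nu x\big(2\sym\bar\nabla\kappa-\bar\nabla_xk-2\sigma_x\bg\big)+\frac{n\nu}{x^2}\kappa_x\bg .
\]
Substitute $\sigma=w+\nu\kappa/x$ and use $\dv_{\bg}\kappa=\sigma_x+\frac12\partial_x\tr_{\bg}k+xc\cdot k$. Again modulo $c\cdot k$, this gives
\[
-2Lh=\bar\Delta\hat k-\frac\nu x\bar\nabla_x\hat k+\frac{2\nu}{x^2}\sym(\der x\otimes\kappa)-2\sym\bar\nabla w+\Big(\dv_{\bg}w-\frac\nu xw_x\Big)\bg .
\]
The connection $\bar\nabla$ differs from the product of $\partial_x$ and $\nabla$ by $xc$. Also $\kappa_i=\hat k_{xi}$ and $\nu\kappa_x=(n-2)\hat k_{xx}-g_x^{ij}\hat k_{ij}$. Hence $w=-2\delta h+xc\cdot h$. If $\delta h=0$, then up to the error in \eqref{Lh}, $Lh$ is $(\partial_x^2-\nu x^{-1}\partial_x+\Box)h$ plus a potential. The potential multiplies the three quantities $h^{xx}-g_{ij}h^{ij}/(n-2)$, $h^{xi}$ and $h^{ij}$ by $2(n-2)x^{-2}$, $\nu x^{-2}$ and $0$. Conjugating with $x^{n-2}$, $x^{n-1}$ and $x^n$ gives \eqref{Lh}.

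The identities \eqref{linb} are \eqref{bianchi} and its variation. The claim on $c_0$ follows from $\bar\Gamma^i_{xx}=0$ and $\bg^{xi}=0$.
\end{proof}

\section{An ultrahyperbolic equation on a thin collar}\label{ultra}

From now on sections may be complex. Let $\Lambda$ be the square root of one plus the non-negative rough Laplacian of the auxiliary metric. For $f$ of dimension $m$ put
\[
\|f\|_s^2=\int_0^\ve\|\Lambda^sf(x)\|^2_{L^2(\hM)}\,x^{m-1}\der x .
\]
Thus $\|Df\|_s=\|\partial_xf\|_s$, if $\partial_xf$ is given the dimension of $f$. For tensors and vector fields on the collar we add the norms of the components. This amounts to using the measure $x^{1-n}\der x$ for $T^{ab}$ and $w^a$.

Call $f$ \emph{regular} if it is a radial $H^2$ function on the ball of radius $\ve$ in $\rr^m$, with values in $H^s(\hM)$ for every $s$. Then $Df=x^{-m}\int_0^xy^{m-1}\Delta f\,\der y$, and by Hardy's inequality $\Delta f$ bounds all second derivatives of $f$ on the ball. It follows that, without any boundary condition,
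\begin{equation}\label{rad}
\|Df\|_s\le C\ve\|\Delta f\|_s,\qquad\|Df\|_s\le C\big(\|f\|_{s+1}+\|\Delta f\|_{s-1}\big).
\end{equation}
To see the second inequality, restrict to an eigenspace $\Lambda=\lambda$. For $\lambda\ve\ge1$ it is the interpolation inequality on the ball, and for $\lambda\ve\le1$ it follows from the first.

If $m\ge2$, then $f$ is regular as soon as $f$, $Df$ and $\Delta f$, computed for $x>0$, have finite norms. The reason is that the homogeneous solution $\partial_xf=x^{1-m}$ has infinite norm.

For every $m\ge1$ we have $x^{(m-1)/2}\|f(x)\|_{H^s}\le C\ve^{-1/2}(\|f\|_s+\|Df\|_s)$. Since $n\ge3$, for a tensor $h$ this implies
\begin{equation}\label{sup}
\sup_x\|x^{-1}h(x)\|_{H^s}\le C_s\,\ve^{-1/2}\big(\|h\|_s+\|Dh\|_s\big),
\end{equation}
where $D$ acts on the components $h_0,h_1,h_2$.

For $\tau\ge1$ choose on each tensor bundle of $\hM$ an invertible pseudodifferential operator $W_\tau$ of order zero with principal symbol $\mathrm e^{-\tau\psi}\,\mathrm{Id}$. The norms $\|f\|_{s,\tau}=\|W_\tau f\|_s$ are equivalent to $\|f\|_s$, and \eqref{rad} holds for them with the same constants. We use two standard rules for a classical pseudodifferential operator $Z$ of order $l$ on $\hM$. The first is
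\begin{equation}\label{rule}
\|cZf\|_{s,\tau}\le C\|f\|_{s+l,\tau}+C_{s,\tau}\big(\|f\|_{s+l-1}+\mu_{s+|l|}\|f\|_0\big).
\end{equation}
Here $C$ is $\sup|c|$ times the norm of $Z:H^l\to L^2$, so it is \emph{independent of $s$ and $\tau$}. The second rule is that $[\Box,Z]$ is a finite sum of operators $cZ'$ of order $l+1$, given by the symbolic calculus, plus a remainder whose value on $f$ is bounded in $\|\cdot\|_s$ by $C_s(\|f\|_{s+l}+\mu_{s+|l|}\|f\|_0)$.

Both rules hold because $\Lambda^sW_\tau$ and $\Box$ have scalar principal symbols. For operators of bounded order the calculus uses only a fixed number of derivatives of $c$; see \cite{Ta}. An operator of high order is written as a sum of operators of order zero composed with differential operators. One then applies the Leibniz rule and the inequality $\|c\|_{C^j}\|f\|_{s-j}\le C_s(\|c\|_{C^0}\|f\|_s+\|c\|_{C^s}\|f\|_0)$.

Let $\chi$ be a real function on $\hM$ that vanishes on $V$ and equals one near $\hM\setminus V'$, and put $A=\chi\Lambda^2\chi$.

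\begin{lemma}\label{Q}
Let $\ve$ be small. If all $\|F\|_s$ are finite, the problem
\[
(\Delta+\Box+\mathrm iA)\vf=F,\qquad\vf|_{x=\ve}=0
\]
has a unique regular solution $\vf=QF$. For $s\ge0$ and $\tau\ge\tau(s)$ it satisfies
\begin{align}
\|\vf\|_{s+1,\tau}&\le C\tau^{-1}\|F\|_{s,\tau}+C_{s,\tau}\big(\|\vf\|_s+\mu_s\|\vf\|_0\big),\label{Q1}\\
\|\vf\|_{s+1}+\ve^{-1}\|\vf\|_s&\le C_s\big(\|F\|_s+\mu_s\|F\|_0\big).\label{Q2}
\end{align}
\end{lemma}

\begin{proof}
We first prove the estimates. Put $Z=\Lambda^sW_\tau$ and $v=Z\vf$, so that
\[
ZF=(\Delta+\Box+\mathrm iA)v+[Z,\Box+\mathrm iA]\vf .
\]
Take the imaginary part of the scalar product with $\Lambda v$. We neglect terms bounded by $C_{s,\tau}\|v\|_1(\|\vf\|_s+\mu_s\|\vf\|_0)$, such as $\|v\|^2_{1/2}$.

The term $\Delta v$ contributes nothing, since $\Delta$ is self-adjoint and commutes with $\Lambda$. The term $\Box v$ contributes at most $C\|v\|_1^2$ in absolute value, since its principal symbol is real. For the same reason $[Z,\mathrm iA]Z^{-1}$, which has order one, is negligible. The term $\mathrm iAv$ contributes at least $\frac12\|\chi v\|^2_{3/2}$, and hence at least $\lambda\|\chi v\|_1^2$ for any prescribed $\lambda$, up to negligible terms.

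Finally, let $\cH_x$ be the Hamiltonian vector field of $\gamma_x^{ij}\xi_i\xi_j$. The principal symbol of $[Z,\Box]Z^{-1}$ is $\mathrm i\tau\cH_x\psi-\mathrm is\cH_x\log|\xi|$. By Lemma \ref{psi} and \eqref{coef}, $\cH_x\psi\ge|\xi|$ over $V'$ if $\ve$ is small. So $\tau\cH_x\psi+\lambda\chi^2|\xi|\ge\tau|\xi|$ over all of $\hM$ for a suitable $\lambda=\lambda(\tau)$. G\aa rding's inequality gives
\[
\big(\tfrac34\tau-C_s\big)\|v\|_1\le\|ZF\|_0+C_{s,\tau}\big(\|\vf\|_s+\mu_s\|\vf\|_0\big),
\]
which is \eqref{Q1}.

Now pair the equation with $\Lambda^{2s}\vf$ and use Poincar\'e's inequality $\|\vf\|_s\le C\ve\|\partial_x\vf\|_s$. This gives
\[
\ve^{-1}\|\vf\|_s\le C_s\big(\|F\|_s+\|\vf\|_{s+1}+\mu_s\|\vf\|_0\big).
\]
For $s=0$ and small $\ve$, this and \eqref{Q1} imply \eqref{Q2}. For $s>0$ the term $\|\vf\|_s$ in \eqref{Q1} is absorbed by interpolation between $\|\vf\|_{s+1}$ and $\|\vf\|_0$, with no further condition on $\ve$.

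For existence, replace $A$ by $A+\alpha\Lambda^2$ with $0<\alpha\le1$. The new term is treated like $A$, so the estimates hold uniformly in $\alpha$. After multiplication by a complex constant, the problem is a strongly elliptic Dirichlet problem on the product of the ball with $\hM$. It has index zero and is injective by \eqref{Q2}, so it is solvable. Now let $\alpha\to0$.
\end{proof}

\section{Solving the linearised equation}\label{solve}

With the operators of Lemma \ref{S} we define, in components,
\[
\cS w=\big(0,\ Sw_0,\ S(w_1-DSw_0)\big).
\]
The last entry is trace-free. By \eqref{delta} we have $\delta\cS w=w$ over $U_1$, and $\cS$ commutes with $\Delta$.

The operator $If=-\int_x^\ve yf(y)\,\der y$ satisfies $DI=1$. By Hardy's inequality it is bounded from dimension $n$ to dimension $n-2$, uniformly in $\ve$. We put
\[
\cN T=T-\big(I(\delta T)_0,0,0\big),\qquad\Pi T=T-\big(I(\delta T)_0,\,0,\,S(\delta T)_1\big).
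\]
Then $(\delta\cN T)_0=0$, $(\delta\cN T)_1=(\delta T)_1$ and $\Pi\cN=\Pi$. Moreover, $\Pi$ is $U$-local and $\delta\Pi T=0$ over $U_1$. Hence $\Pi^2=\Pi$ over $U$.

Let $Y$ be the space of tensors $F$ on $(0,\ve)\times\hM$ with $(\delta F)_0=0$ for which all the norms $\tn F_s=\|F\|_s+\|\delta F\|_s$ are finite. Define $\tn F_{s,\tau}$ likewise. For $F\in Y$ we apply $Q$ to each component and put
\[
\vf=QF,\qquad w=\delta\vf,\qquad h=\vf-\cS w .
\]
Then the gauge condition $\delta h=0$ holds over $U_1$. We have to show that the correction $\cS w$ costs no derivatives. For a cut-off function $\eta$ supported in $V$, let
\[
N_s=\|\vf\|_{s+1}+\|D\vf\|_s+\|\eta w\|_s+\|\eta Dw\|_{s-1}+\|\eta D^2w_0\|_{s-2},
\]
and define $N_{s,\tau}$ likewise. For $s\ge4$ we write $\lot$ for $C_{s,\tau}(\tn F_{s-1}+\mu_s\tn F_3)$.

\begin{lemma}\label{N}
For $s\ge3$ we have $N_s\le C_s(\tn F_s+\mu_s\tn F_3)$. Moreover, $N_3\le C\ve\tn F_4$, and
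\[
N_{s,\tau}\le C_s\tau^{-1}\tn F_{s,\tau}+\lot\qquad(s\ge4,\ \tau\ge\tau(s)).
\]
\end{lemma}

\begin{proof}
Integration by parts shows that $\|\ell f\|_s=\|Df\|_s$ if $f$ vanishes at $x=\ve$. So $w$ is bounded by $\vf$, $\nabla\vf$ and $D\vf$. Put $R=[\Box,\delta]\vf$. We have $\Delta\vf=F-(\Box+\mathrm iA)\vf$, and over $V$
\begin{equation}\label{w}
\Delta w=\delta F-\Box w+R,\qquad\Delta Dw_0=-D\Box w_0+DR_0 .
\end{equation}
The last equation contains no derivative of $F$ because $(\delta F)_0=0$.

Over $V$ the operator $\Box$ commutes with $\tr$, and \eqref{coef} gives $[\Box,D]=c\nabla^2$ and $[\Box,\ell]=x^2c\nabla^2$. Thus $R$ is bounded by the tangential derivatives of $\vf$ up to order two. More precisely,
\[
R_0=c\nabla^2\vf_0+x^2c\cdot(\nabla^2\vf_2,\nabla^2\vf_1,\nabla\vf_1,\vf_1)+Z\vf_1 ,
\]
where $Z$ is a differential operator of order at most two that does not depend on $x$. Now $Dc=x^{-2}\vt c$, and $x^{-2}\vf_0$ has the same norm in dimension $n+2$ as $\vf_0$ has in dimension $n-2$. Hence $DR_0$ is bounded by the tangential derivatives of $\vf$ and $D\vf$ up to order two.

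It follows successively that $w$ and $Dw_0$ are regular over $V$. Apply the second inequality in \eqref{rad} to $\vf$, $\eta w$ and $\eta Dw_0$, in this order and with decreasing cut-off functions. By \eqref{rule} and \eqref{w}, each term of $N_{s,\tau}$ is bounded by a multiple of the preceding ones that is independent of $\tau$, up to lower order terms. The same holds for $N_s$. The first and the last claim now follow from \eqref{Q2} and \eqref{Q1}. If we use the first inequality in \eqref{rad} instead, we get $N_3\le C\|\vf\|_3+C\ve(N_4+\tn F_3)$, with a larger cut-off function in $N_4$. By \eqref{Q2} this gives the second claim.
\end{proof}

\begin{proposition}\label{prop1}
If $\ve$ is small, there is a real tensor $h$ with
\[
\delta h=0\quad\text{and}\quad\Pi(\G+Lh)=0\quad\text{over }U,
\]
such that $\|h\|_{s+1}+\|Dh\|_s\le C_s(|\G|_{s+1}+\mu_s|\G|_5)$ for all $s\ge4$.
\end{proposition}

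\begin{proof}
Let $F\in Y$, and define $h$ as above. By \eqref{Lh} and \eqref{w}, over $U_1$ we have
\[
Lh=\Pi F+\cE,\qquad\cE=-\cS R-[\Box,\cS]w+c\cdot(h,\vt h,x\nabla h),
\]
because $F-\cS\delta F=\Pi F$. The terms of $\cS R$ and $[\Box,\cS]w$ that contain $D$ are $SSDR_0$ and $[\Box,SS]Dw_0+SS[\Box,D]w_0$. Since $S$ has order $-1$, the two rules of Section \ref{ultra} give, for any cut-off function $\zeta$ supported in $U_1$,
\begin{equation}\label{err}
\|h\|_{s+1,\tau}+\|Dh\|_{s,\tau}+\|\zeta\cE\|_{s,\tau}+\|\zeta b\|_{s,\tau}\le C_sN_{s,\tau}+\lot
\end{equation}
For the term $b=\ve x^\beta c\cdot(x^{-1}h,\partial_xh,\nabla h)$ from \eqref{linb} we have used \eqref{sup} and the fact that $x^\beta$ is square integrable for $x^{1-n}\der x$. For $s=3$ and without weights, the left side of \eqref{err} is at most $CN_3$.

The divergence of $\cE$ is controlled by the Bianchi identity. Since $\delta\Pi F=0$ over $U_1$, equation \eqref{linb} gives
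\[
\delta\cE=xc_0(\Pi F+\cE)+b .
\]
Fix $\zeta$ equal to one on $U$, and define $\cK:Y\to Y$ by $\cK F=\cN(\zeta\cE)$. By \eqref{rule}, $\|\zeta xc_0\Pi F\|_{s,\tau}\le C\ve\tn F_{s,\tau}+\lot$ Together with \eqref{err} and Lemma \ref{N} this yields
\begin{equation}\label{K}
\tn{\cK F}_{s,\tau}\le\big(C\ve+C_s\tau^{-1}\big)\tn F_{s,\tau}+\lot,\qquad\tn{\cK F}_3\le C\ve\tn F_4,
\end{equation}
where $C$ is independent of $s$ and $\tau$.

Take $C\ve\le\frac18$, and for each $s$ fix $\tau$ with $C_s\tau^{-1}\le\frac18$. For $s=4$ the lower order terms are $C'\tn F_3$. So, for small $\ve$, the operator $\cK$ has norm at most $\frac12$ with respect to $\tn F_{4,\tau}+2C'\tn F_3$. For $s>4$, interpolation in \eqref{K} gives
\[
\tn{\cK F}_{s,\tau}\le\tfrac12\tn F_{s,\tau}+C_s\mu_s\tn F_4 ,
\]
with no further condition on $\ve$. Hence the Neumann series converges in all norms, and
\[
\tn{(1+\cK)^{-1}F}_s\le C_s\big(\tn F_s+\mu_s\tn F_4\big).
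\]

Let $T=E(\G|_U)$. The operator $E$ commutes with the part of $\delta$ that contains no tangential derivatives. Therefore $\delta\G=xc_0\G$ implies $\tn{\cN T}_s\le C_s(|\G|_{s+1}+\mu_s|\G|_0)$. Take $F=-(1+\cK)^{-1}\cN T$. Then over $U$
\[
\Pi Lh=\Pi(F+\cK F)=-\Pi\G .
\]
As $\delta$, $L$ and $\Pi$ are real, we may replace $h$ by its real part. The estimate follows from \eqref{err} and Lemma \ref{N}.
\end{proof}

It remains to bring the solution back into normal form.

\begin{proposition}\label{prop2}
There is an integer $d$ with the following property. If $\ve$ is small and $|u|_d\le\ve$, there is a tangential symmetric tensor $v$ on $(0,\ve)\times U$ with
\begin{gather*}
|v|_s\le C_s\ve^{-d}\big(1+|u|_{s+d}\big)\ \text{ for all }s,\qquad|v|_0\le C\ve^{-d}|\G(u)|_d,\\
|\G(u)+\G'(u)v|_0\le C\ve^{-d}|\G(u)|_d^2 .
\end{gather*}
\end{proposition}

\begin{proof}
We work over $U$ and write $\cM_s$ for $C_s\ve^{-d}(|\G|_{s+d}+\mu_s|\G|_d)$. Let $h$ be as in Proposition \ref{prop1}, and put $r=\G+Lh$. By \eqref{linb}, $\delta r=xc_0r+b$. The equation $\Pi r=0$ says that
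\begin{equation}\label{r}
r^{xi}=0,\qquad(r^{ij})=S\big((\delta r)^i\big),\qquad r^{xx}=-x^{n-2}\int_x^\ve y^{2-n}(\delta r)^x\,\der y .
\end{equation}

\emph{Step 1: derivatives in $x$.} We show that $|h|_{s,1}\le\cM_s$. Put $G=x^{-1}h$ and $r'=(r^{ij})$. In this step all norms are Sobolev norms on one block, and the constants are the same for all blocks.

By Lemma \ref{L} and \eqref{r}, $r'=S(xc_0r'+b)$, where only tangential components are used. For each $x$ the operator $1-Sxc_0$ is invertible on $L^2(U)$, because $\ve$ is small. It is then invertible on every $H^s(U)$, because $S$ gains a derivative. So $r'$ has as many derivatives in $x$ as $b$. We have $\|Sf\|_{H^s}\le C\|\vt^sf\|_{L^2}+C_s\|f\|_{H^{s-1}}$ with $C$ independent of $s$. The highest derivatives of $r'$ can therefore be absorbed, and
\begin{equation}\label{r'}
\|r'\|_{H^s}\le C_s\big(\|b\|_{H^s}+\mu_s\|b\|_{L^2}\big).
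\end{equation}
Here $b=c\cdot\G\cdot(G,\vt G,\nabla G)$. The tangential part of \eqref{Lh} and the $\vt$-derivative of $\delta h=0$ give
\[
\vt^2G=c\cdot\big(G,\vt G,\nabla G,\vt\nabla G,\nabla^2G,r',\G\big).
\]
By induction $G$ is smooth on the closed block, and
\[
\|G\|_{H^{s+2}}\le C_s\big(\|\nabla G\|_{H^{s+1}}+\|G\|_{H^{s+1}}+\mu_s\|G\|_{L^2}+\|\G\|_{H^s}+\mu_s\|\G\|_{L^2}\big).
\]
By interpolation, the first two terms on the right are bounded by an arbitrarily small multiple of the left side plus a multiple of the $L^2$ norms of the purely tangential derivatives of $G$ up to order $s+2$. These are bounded by \eqref{sup} and Proposition \ref{prop1}. This proves the claim.

\emph{Step 2: the error.} Step 1 and \eqref{r'} give $|b|_s+|r'|_s\le\cM_s$ and $|b|_0+|r'|_0\le C\ve^{-d}|\G|_d^2$. Since $\beta<n-2$, the integral operator in \eqref{r} has norm $O(\ve)$ with respect to $|\cdot|_0$. The norm $|xc_0r|_0$ is finite, because $r$ is square integrable for $x^{1-n}\der x$ and $\beta<n/2$. Hence $|r^{xx}|_0$ is finite and at most $C\ve(|r|_0+|b|_0)$. Thus
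\begin{equation}\label{quad}
|r|_0\le C\ve^{-d}|\G|_d^2 .
\end{equation}

\emph{Step 3: the normal form.} Let $k$ be the variation of $\bg$ that belongs to $h$. Define a vector field $X=xf\partial_x+X^i\partial_i$ by integrating
\[
\vt f=\tfrac12k_{xx},\qquad\vt X^i=xg_x^{ij}\big(k_{xj}-x\partial_jf\big)
\]
from $x=0$. Then $k'=k-x^2\mathcal L_Xg_+$ is tangential, and $|f|_{s,1}+|X^i|_{s,2}+|k'|_{s,1}\le\cM_s$. Put $v=x^{-2}k'$. The naturality of the Einstein tensor gives
\[
\G+\G'(u)v=r-\mathcal L_X\G-4f\G .
\]
With \eqref{quad} this proves the last estimate of the proposition. It also shows that the tangential part $T$ of $\G'(u)v$ satisfies $|T|_s\le\cM_s$.

The variation of \eqref{ode} is
\[
\vt(\vt-n)k'=x^2c\cdot\big(T,k',\vt k',\nabla k',\nabla^2k'\big).
\]
Suppose that $|k'|_{s,\alpha}\le\cM_s$ for all $s$ and some $\alpha\ge1$. Then the right side satisfies the same bounds with the weight $\alpha'=\min(\alpha,\beta)+2$, and $0<\alpha'<n$. Invert $\vt-n$ by integrating from $x=\ve$, and then $\vt$ by integrating from $x=0$. This gives $|k'|_{s,\alpha'}\le\cM_s$. Starting from $\alpha=1$, we reach the weight $\beta+2$ in at most $n$ steps. So $|v|_s\le\cM_s$, and with \eqref{moser} this gives the first two estimates.
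\end{proof}

\section{Convergence}\label{conv}

We now prove Theorem \ref{theo2} by Moser's iteration \cite{Mo,SR}. The norms $|\cdot|_s$ admit smoothing operators $J_\theta$, $\theta\ge1$, with
\[
|J_\theta v|_{s+l}\le C_{s,l}\theta^l|v|_s,\qquad|v-J_\theta v|_s\le C_{s,l}\theta^{-l}|v|_{s+l}.
\]
To obtain them, extend $x^{-\beta}v$ to $\rr\times\hM$, with $\log(\ve/x)$ as coordinate, and mollify. The constants are independent of $\ve$, and the interpolation inequalities follow.

Put $\theta_0=\ve^{-1}$ and $\theta_{j+1}=\theta_j^{3/2}$. Starting from $u_0=0$, let $v_j$ be given by Proposition \ref{prop2} for $u_j$, and put
\[
u_{j+1}=u_j+J_{\theta_j}v_j,\qquad e_j=|\G(u_j)|_0,\qquad a=6d+1.
\]
We show by induction that, for small $\ve$,
\begin{equation}\label{ind}
|u_j|_d\le\ve,\qquad e_j\le\theta_j^{-16a}.
\end{equation}
For $j=0$ this follows from \eqref{moser}. As long as it holds, we have
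\[
1+|u_{j+1}|_{s+d}\le C_s\theta_j^{2d}\big(1+|u_j|_{s+d}\big).
\]
Since $\theta_0\cdots\theta_{j-1}\le\theta_j^2$ and $C_s^j\le C_s'\theta_j$, it follows that $|v_j|_s+|\G(u_j)|_s\le C_s\theta_j^{5d+1}$ for all $s$. Interpolation gives $|\G(u_j)|_d\le C\theta_j^{5d+1}e_j^{15/16}$. This bounds $|v_j|_0$, and a second interpolation gives
\begin{equation}\label{v}
|v_j|_s\le C_s\theta_j^ae_j^{7/8}\qquad\text{for all }s.
\end{equation}
In particular, $|u_{j+1}|_d\le C\sum_{i\le j}\theta_i^{-13a}\le\ve$. By \eqref{moser} and Proposition \ref{prop2}, for every $l$,
\begin{equation}\label{e}
e_{j+1}\le C\big(\theta_j^d|\G(u_j)|_d^2+|v_j-J_{\theta_j}v_j|_d+|v_j|_d^2\big)\le C_l\big(\theta_j^{2a}e_j^{7/4}+\theta_j^{-l}\big).
\end{equation}
For $l=26a$ and small $\ve$ this is at most $\theta_j^{-24a}=\theta_{j+1}^{-16a}$. So \eqref{ind} holds for all $j$.

Now fix $\ve$. If $e_j=O(\theta_j^{-\lambda})$ with $\lambda\ge16a$, then \eqref{e} gives $e_j=O(\theta_j^{-13\lambda/12})$. So $e_j$ decays faster than every power of $\theta_j$. By \eqref{v}, the sequence $u_j$ converges in every norm $|\cdot|_s$. Its limit $u$ satisfies $\G(u)=0$, so $g_x=g_x^\infty+x^2u$ defines an Einstein metric on $(0,\ve)\times U$.

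It remains to find the expansion. All derivatives $\vt^j\nabla^l$ of $g_x-g$ are $O(x^2)$, and \eqref{ode} has the form
\[
\vt(\vt-n)g_x=\vt g_x*\vt g_x+x^2\mathcal R(g_x),
\]
where $\mathcal R$ is a tangential differential operator. Suppose that $g_x$ is a finite sum of terms $x^j(\log x)^la_{jl}$ with smooth $a_{jl}$, plus a remainder all of whose derivatives $\vt^j\nabla^l$ are $O(x^\alpha)$, where $\alpha>0$ is not an integer. Then the right side has such an expansion with remainder $O(x^{\alpha+2})$. Integrating the ordinary differential equation gives the same for $g_x$. Starting with $\alpha=3/2$, we obtain a complete expansion.

The only positive indicial root is $n$. So the terms of lower order are even and are determined recursively by $g$. If $n$ is odd, the right side has no term of order $n$. Then no logarithm ever occurs, and $g_x$ is smooth up to $x=0$. If $n$ is even, the recursion produces only monomials in $x^2$ and $x^n\log x$. This completes the proof of Theorems \ref{theo2} and \ref{theo1}.

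\section{$pp$-waves that are not analytic}\label{pp}

We conclude with the metrics of \cite{LN}, which show where the term of order $n/2$ comes from. In this section $(z^1,\dots,z^{n-2},u,r)$ are coordinates, and
\[
g(\rho)=\sum_{i=1}^{n-2}(\der z^i)^2+2\,\der u\,\big(\der r+F(\rho,z,u)\,\der u\big),\qquad F(0,z,u)=f(z,u).
\]
By \cite[Lemma 1]{LN}, the metric \eqref{amb} is Ricci-flat if and only if
\begin{equation}\label{ppeq}
2\rho F_{\rho\rho}+(2-n)F_\rho=\Delta_zF .
\end{equation}

\begin{proposition}
Let $n$ be odd. If \eqref{ppeq} has a solution on $\rho\le0$ that is smooth up to $\rho=0$, then $f$ is real analytic in $z$.
\end{proposition}

\begin{proof}
The function $\partial_\rho^kF$ solves \eqref{ppeq} with $2-n$ replaced by $m=2-n+2k$. Choose $k$ with $m\ge1$, and put $\rho=-|y|^2/2$ with $y\in\rr^m$. Then $\partial_\rho^kF$ becomes a smooth harmonic function of $(y,z)$, so it is analytic. Its value at $\rho=0$ is $\Delta_z^kf/\prod_{j=1}^k(2j-n)$. As $\Delta_z^k$ is elliptic, $f$ is analytic in $z$.
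\end{proof}

\begin{example}
Let $n=3$, and let $f$ be smooth with compact support in $z$. Denoting the Fourier transform in $z$ by a hat, put
\[
\widehat F=\operatorname{Re}\big((1+\sigma)\mathrm e^{-\sigma}\big)\widehat f,\qquad\sigma=\sqrt{-2\rho}\,|\xi| .
\]
This solves \eqref{ppeq} on both sides of the cone and gives an ambient metric as in Theorem \ref{theo1}. For $\rho<0$, the coefficient of $|\rho|^{3/2}$ is a non-zero multiple of $(-\Delta_z)^{3/2}f$. Thus it depends non-locally on the conformal structure.
\end{example}

Our hypothesis concerns all geodesics, and not only the null ones, because the rays of the operator in Lemma \ref{Q} are reflected at $x=\ve$. We do not know whether the conformally invariant condition that $K$ imprisons no \emph{null} geodesic is sufficient, nor whether every closed smooth conformal manifold of indefinite signature has an ambient metric.

\begin{thebibliography}{99}
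\bibitem{An} M.~T. Anderson, Existence and stability of even-dimensional asymptotically de Sitter spaces, \emph{Ann. Henri Poincar\'e} 6 (2005).
\bibitem{Do} S.~Doi, On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions, \emph{J. Math. Kyoto Univ.} 34 (1994).
\bibitem{DH} J.~J. Duistermaat and L.~H\"ormander, Fourier integral operators II, \emph{Acta Math.} 128 (1972).
\bibitem{EK} A.~Enciso and N.~Kamran, Lorentzian Einstein metrics with prescribed conformal infinity, \emph{J. Differential Geom.} 112 (2019); arXiv:1412.4376.
\bibitem{FG1} C.~Fefferman and C.~R. Graham, Conformal invariants, \emph{Ast\'erisque}, hors s\'erie (1985).
\bibitem{FG2} C.~Fefferman and C.~R. Graham, \emph{The ambient metric}, Ann. of Math. Studies 178, Princeton University Press, 2012.
\bibitem{F1} H.~Friedrich, Existence and structure of past asymptotically simple solutions of Einstein's field equations with positive cosmological constant, \emph{J. Geom. Phys.} 3 (1986).
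\bibitem{F2} H.~Friedrich, Einstein equations and conformal structure: existence of anti-de Sitter-type space-times, \emph{J. Geom. Phys.} 17 (1995).
\bibitem{GY} J.~Goodman and D.~Yang, Local solvability of nonlinear partial differential equations of real principal type, preprint, 1988.
\bibitem{GS} M.~J. Gursky and G.~Sz\'ekelyhidi, A local existence result for Poincar\'e--Einstein metrics, \emph{Adv. Math.} 361 (2020); arXiv:1712.04017.
\bibitem{Hi} P.~Hintz, Asymptotically de Sitter metrics from scattering data in all dimensions, arXiv:2311.02739.
\bibitem{IMOT} P.~Isett, Y.~Mao, S.-J. Oh and Z.~Tao, Integral formulas for under/overdetermined differential operators via recovery on curves and the finite-dimensional cokernel condition I: General theory, arXiv:2509.04617.
\bibitem{KPRV} C.~E. Kenig, G.~Ponce, C.~Rolvung and L.~Vega, Variable coefficient Schr\"odinger flows for ultrahyperbolic operators, \emph{Adv. Math.} 196 (2005).
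\bibitem{Ki} S.~Kichenassamy, On a conjecture of Fefferman and Graham, \emph{Adv. Math.} 184 (2004).
\bibitem{LN} T.~Leistner and P.~Nurowski, Ambient metrics for $n$-dimensional $pp$-waves, \emph{Comm. Math. Phys.} 296 (2010).
\bibitem{Me} R.~R. Metsaev, Shadows, currents and AdS fields, \emph{Phys. Rev. D} 78 (2008); arXiv:0805.3472.
\bibitem{Mo} J.~Moser, A new technique for the construction of solutions of nonlinear differential equations, \emph{Proc. Nat. Acad. Sci. U.S.A.} 47 (1961).
\bibitem{RS} I.~Rodnianski and Y.~Shlapentokh-Rothman, The asymptotically self-similar regime for the Einstein vacuum equations, \emph{Geom. Funct. Anal.} 28 (2018).
\bibitem{SR} X.~Saint Raymond, A simple Nash--Moser implicit function theorem, \emph{Enseign. Math.} 35 (1989).
\bibitem{Se} R.~T. Seeley, Extension of $C^\infty$ functions defined in a half space, \emph{Proc. Amer. Math. Soc.} 15 (1964).
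\bibitem{Sm} K.~T. Smith, Formulas to represent functions by their derivatives, \emph{Math. Ann.} 188 (1970).
\bibitem{Ta} M.~E. Taylor, \emph{Pseudodifferential operators and nonlinear PDE}, Birkh\"auser, 1991.
\end{thebibliography}
\end{document}
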